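# Lattice polymers are adsorbed by an arbitrarily weak penetrable surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that self-avoiding walk on $\mathbb Z^d$, $d\ge2$, is adsorbed by a penetrable hyperplane at every positive attraction. This identifies the critical point of the model of Hammersley, Torrie and Whittington (1982) as $\beta_c=0$. We prove the same for lattice trees, site animals, and bond animals counted by edges. For these branched polymers we also show that the diameter at size $n$ is at most $n^{1-c}$ with high probability.

## 1. Introduction

Fix $d\ge2$. The *height* of a point of $\mathbb Z^d$ is its last coordinate. A polymer at a penetrable surface may occupy all of $\mathbb Z^d$, and receives a weight $e^\beta$ for each of its vertices at height $0$. Let $F(\beta)$ be its free energy per monomer, minus the value at $\beta=0$. Then $F(\beta)=0$ for $\beta\le0$, and the adsorption point is
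$$\beta_c=\sup\{\beta:F(\beta)=0\}.$$

### Previous results

For self-avoiding walk (SAW), Hammersley, Torrie and Whittington [HTW] proved that the free energy exists and that $0\le\beta_c<\infty$. They also proved that the critical point of an *impenetrable* surface is strictly positive. In the penetrable case the standing conjecture is $\beta_c=0$.

Madras [M2] states this as an open problem for walks, trees and animals. (An earlier preprint on the walk problem, arXiv:1408.6880, was to our knowledge withdrawn.) He proves it conditionally, assuming that at least a polynomially small fraction of the polymers of size $n$ have span at most $n/\log^2n$. For walks, the assumption concerns bridges.

In high dimensions the lace expansion gives strong displacement estimates [HS1, HS2]. In low dimensions the known estimates are far from Madras's hypothesis:

- For SAW on $\mathbb Z^d$, Duminil-Copin and Hammond [DH] proved that the span is $o(n)$. The best quantitative bound is $n/\exp(c\log^*n)$, due to Arikök, Panagiotis, Pischke and Powell [APPP].
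- The bound $O(n/\log n)$ of [KP], and the exponent $3/4$ announced in [O], are specific to the honeycomb lattice.
- For trees and animals in low dimensions we know of no earlier $o(n)$ bound.

### New results

Let $c_n$ be the number of $n$-step SAWs from $0$, and let $\mu=\lim c_n^{1/n}$. Let $V:\mathbb Z\to\mathbb R$ have finite support. In the *site model*, $H_V(\omega)$ is the sum of $V$ over the heights of $\omega_1,\dots,\omega_n$. In the *edge model*, it is the sum of $V$ over the heights of the horizontal edges of $\omega$, that is, the edges whose two ends have equal height. Put
$$F(V)=\liminf_{n\to\infty}\frac1n\log\sum_{|\omega|=n}e^{H_V(\omega)}-\log\mu .$$

**Theorem 1.** *Let $d\ge2$. In both models, $\sum_hV(h)>0$ implies $F(V)>0$. In particular, taking $V=\beta\mathbf 1_{\{0\}}$, self-avoiding walk at a penetrable surface has $\beta_c=0$.*

A *branched polymer* will mean an object from one fixed class among the following:

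- (T) lattice trees, that is, finite subtrees of $\mathbb Z^d$;
- (S) site animals, that is, finite connected sets of vertices;
- (B) bond animals, that is, finite connected sets of edges.

Its *cells* are its vertices in cases (T) and (S), and its edges in case (B). Its size $|A|$ is the number of cells. Let $\mathcal P_n$ be the set of polymers of size $n$ up to translation, and $t_n=|\mathcal P_n|$. Classically, $t_{m+n}\ge t_mt_n$ and $\lambda=\lim t_n^{1/n}$ is finite [Kl1, Kl2]. With $\sigma(A)$ the number of vertices of $A$ at height $0$, put
$$F(\beta)=\liminf_{n\to\infty}\frac1n\log\sum_{A\ni0,\ |A|=n}e^{\beta\sigma(A)}-\log\lambda .$$

**Theorem 2.** *Let $d\ge2$. The following hold in each of the cases (T), (S), (B).*

*(a) There are $c,C>0$ such that for $n\ge2$, $0<\varepsilon\le1$ and $A$ uniform in $\mathcal P_n$,*
$$\Pr\big(\operatorname{diam}A\ge\varepsilon n\big)\le\exp\big(C\log^2n-c\,\varepsilon^{21}n^{1-1/d}\big).$$
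*Here the diameter is taken in the graph metric of $A$, so it also bounds the span. Thus $\operatorname{diam}A\le n^{1-\frac{d-1}{21d}+o(1)}$ with high probability.*

*(b) For every $p>21d/(d-1)$ we have $F(\beta)\ge\beta^p$ for all small $\beta>0$. In particular $\beta_c=0$.*

Theorem 1 bypasses Madras's hypothesis and gives no rate. Theorem 2 proves the hypothesis for these three classes, with a power to spare. Bond animals counted by *vertices*, which is the convention for animals in [M2], are not covered.

### Method

Our argument for walks resembles the block analysis of a copolymer in an emulsion by den Hollander and Pétrélis [HP]. Their path crosses a directed chain of blocks. They decide whether an interface raises the free energy by evaluating the perturbed weight of one block at the optimizer of the unperturbed problem, and by comparing a first-order gain with a second-order cost.

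Our model is undirected, and we use no theorem of [HP]. The blocks are Kesten's irreducible bridges, and the unperturbed optimizer is the flat height profile. The resulting one-block criterion is Lemma 3.

The new difficulty is that the block size has an unknown heavy tail. If there is no adsorption, the criterion forces this tail to be slowly varying, so bridges are scarce. Lemma 4 shows that scarcity of bridges forces the walk to visit typical heights many times. This increases the gain enough to give a contradiction.

For branched polymers, the corresponding one-block comparison is Madras's. The new input is Theorem 2(a). We prove it by showing that a tree with a long path has many cuts whose positions can be recovered cheaply from the two pieces.

Constants $c,C$ are positive and may change from line to line. They depend only on $d$, the model and, in Section 2, on $V$.

## 2. Self-avoiding walk

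### 2.1 Known facts

A *bridge* is a SAW $\gamma$ from $0$, of length $n\ge0$, whose first coordinates satisfy $0<\gamma_i^{(1)}\le\gamma_n^{(1)}$ for $1\le i\le n$. So bridges advance parallel to the surface. A bridge of positive length is *irreducible* if it is not a concatenation of two bridges of positive length. Equivalently, none of the hyperplanes $x_1=j+\frac12$, $1\le j<\gamma_n^{(1)}$, is crossed exactly once. Every bridge factors uniquely into irreducible ones.

Let $\chi(z)$ and $B(z)$ be the length generating functions of SAWs and of bridges. We use three published results.

**(K)** The weights $\mu^{-|\gamma|}$ of the irreducible bridges sum to $1$ [Ke].

**(HW)** $\chi(z)\le z^{-1}e^{2B(z)-2}$ for $0<z<1/\mu$ ([HW]; see [MS, (3.1.13)]).

**(DH)** For each $v>0$, the fraction of $n$-step SAWs that reach distance $vn$ from $0$ decays exponentially in $n$ [DH, Theorem 1.1].

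Let $\mathbb P$ and $\mathbb E$ refer to the law on irreducible bridges given by (K). For such a bridge, let $N$ be its length, $X$ its final height, and $W$ the number of heights it visits. The first step is $e_1$, so $|X|<W\le N$. For real $L,g\ge1$ define
$$\Phi(L)=\mathbb E\big[\min(1,W^2/L^2)\big],\qquad R(g)=\mathbb E\big[N^2;\,W>N/g\big].$$
By dominated convergence, $\Phi(L)\to0$ as $L\to\infty$. By (DH) and $c_n=\mu^{n+o(n)}$,
$$R(g)<\infty\quad\text{for every }g. \tag{1}$$

We define the local time $\ell(h)$ of an irreducible bridge as follows. In the site model it counts the $i\in[1,N]$ for which $\gamma_i$ has height $h$. In the edge model it counts the horizontal edges at height $h$, except that the first edge is counted half at height $0$ and half at height $X$. Put $J=\sum_h\ell(h)$. There is $\delta>0$ such that
$$\mathbb E[N^2;\,J<\delta N]<\infty. \tag{2}$$
In the site model this is trivial, since $J=N$. For the edge model, at most $\binom nj(2d)^j2^{j+1}$ SAWs of length $n$ have $j$ horizontal steps, because every vertical run is monotone. For small $\delta$, the sum of these numbers over $j<\delta n$ is $O((3/2)^n)$. Since $\mu\ge2$, (2) follows.

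### 2.2 The one-block criterion

Let $V$ be supported in $[-r,r]$, with $r$ an integer. Put $\beta=\sum_hV(h)>0$ and $b=\beta/(2r+1)$.

**Lemma 3.** *If $F(V)\le0$, then for all $L\ge r+1$,*
$$\mathbb E\big[W(e^{bJ/W}-1);\,W\le L\big]\le9L\,\Phi(L). \tag{3}$$

*Proof.* Assign to an irreducible bridge started at height $x$ the energy $U_x=\sum_hV(x+h)\ell(h)$. For a concatenation that starts and ends at the same height, these energies add up to $H_V$, in both models. Define
$$K_M(x,y)=\mathbb E\big[e^{U_x};\,X=y-x,\ N\le M\big],\qquad x,y\in\mathbb Z.$$

*The kernel is symmetric.* Let $\mathsf r$ be the reflection of the first coordinate. Set $\gamma^*_0=0$ and $\gamma_i^*=e_1+\mathsf r(\gamma_{N+1-i}-\gamma_N)$ for $1\le i\le N$. This is a length-preserving involution of the irreducible bridges, with $X^*=-X$ and $\ell^*(h)=\ell(h+X)$. Hence $U^*_{x+X}=U_x$, and so $K_M(x,y)=K_M(y,x)$.

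*Its restriction to a finite set $I$ has no eigenvalue $\rho>1$.* Otherwise the $2k$-th power of the restriction has trace at least $\rho^{2k}$. Then for some $x\in I$ and $n\le2kM$, the $n$-step bridges from height $x$ to height $x$ satisfy
$$\sum\mu^{-n}e^{H_V}\ge\frac{\rho^{2k}}{2kM|I|}.$$
Fix $k$ so that the right side exceeds $1$. Walk vertically from $0$ to height $x$, concatenate arbitrarily many such bridges, and finish with fewer than $n$ steps $e_1$. These walks show that $F(V)>0$, contrary to assumption.

Letting $M\to\infty$, we obtain for every finitely supported $f\ge0$, with $\|\cdot\|$ the $\ell^2(\mathbb Z)$ norm,
$$\mathbb E\sum_xf(x)f(x+X)e^{U_x}\le\|f\|^2. \tag{4}$$

Take the truncated flat profile $f(x)=\min\{1,(4-|x|/L)_+\}$. Then $\|f\|^2\le9L$ and $\|f(\cdot+1)-f\|^2\le2/L$. Hence
$$\sum_xf(x)f(x+X)=\|f\|^2-\tfrac12\|f(\cdot+X)-f\|^2\ge\|f\|^2-W^2/L .$$

Suppose $W\le L$. Then $U_x$ vanishes outside an interval of $W+2r$ integers contained in $[-2L,2L]$. On that interval $f(x)f(x+X)=1$. Since $\sum_xU_x=\beta J$, Jensen's inequality gives
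$$\sum_xf(x)f(x+X)(e^{U_x}-1)\ge(W+2r)\big(e^{\beta J/(W+2r)}-1\big)\ge W\big(e^{bJ/W}-1\big).$$

Insert the last two bounds in (4), and discard the nonnegative contribution of $\{W>L\}$. The left side of (3) is then at most
$$\mathbb E[W^2/L;\,W\le L]+9L\,\mathbb P(W>L)\le9L\,\Phi(L).\qquad\blacksquare$$

### 2.3 If bridges are scarce, walks are slow

The next lemma is unconditional.

**Lemma 4.** *Let $L,g\ge1$ and $z=e^{-1/L}/\mu$. Put $S=(2B(z)/z)^{12g}$ and $Q=2egS$. If $2Q\le L$, then $R(g)\le CQ^4$.*

*Proof.* Give a walk $\omega$, taken up to translation, the weight $z^{|\omega|}$.

Call a SAW a *column* if its minimal height is attained at one endpoint and its maximal height at the other. Length zero is allowed. Prepending a vertical step turns a column into a bridge in direction $e_d$ or $-e_d$. So the columns have total weight at most $2B(z)/z$.

*Claim.* The SAWs that visit the height of each of their endpoints at most $3g$ times have total weight at most $S$.

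We use the Hammersley–Welsh decomposition. Let such a walk have length $m$, and let $\tau_0$ be a time of minimal height. While $\tau_j<m$, let $\tau_{j+1}$ be the last time at which the height attains its maximum (for even $j$) or its minimum (for odd $j$) over $[\tau_j,m]$. Then $\tau_{j+1}>\tau_j$.

The piece between $\tau_j$ and $\tau_{j+1}$ is a column, and it visits every height visited during $[\tau_j,m]$. In particular it visits the final height. Each time belongs to at most two pieces, so there are at most $6g$ pieces. The same argument applies backwards from $\tau_0$. Thus the walk is a concatenation of $\lfloor12g\rfloor$ columns, some possibly of length zero. This proves the claim.

Now let $n\ge Q$, and let $a_n$ count the irreducible bridges with $N=n$ and $W>n/g$. For such a bridge, at most $n/(2g)$ heights occur more than $2g$ times among $\gamma_1,\dots,\gamma_n$. So there are at least $n/(2g)$ times whose height is visited at most $2g+1\le3g$ times by the whole bridge.

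Cut the bridge at $k=\lfloor n/Q\rfloor$ of these times. The number of choices is at least $(n/(2gk))^k\ge(eS)^k$. The $k+1$ pieces determine the bridge and the cuts, and the claim applies to all pieces except the first and the last. Therefore
$$a_nz^n(eS)^k\le\chi(z)^2S^{k-1}.$$
Using (HW), $B(z)\le Q$ and $1/L\le1/(2Q)$, we get
$$\mathbb P(N=n,\ W>n/g)=a_nz^ne^{n/L}\le C\exp\Big(4Q-\frac n{2Q}\Big).$$
For $n\ge16Q^2$ this is at most $Ce^{-n/(4Q)}$. Hence
$$R(g)\le(16Q^2)^2+C\sum_nn^2e^{-n/(4Q)}\le CQ^4.\qquad\blacksquare$$

### 2.4 Proof of Theorem 1

Suppose $F(V)\le0$. Write $L=e^t$ and
$$u(t)=-\log\Phi(e^t).$$
The function $u$ is continuous and nondecreasing, and tends to infinity. Off the discrete set where $L$ is an integer it is smooth, with
$$u'(t)=\frac{2\,\mathbb E[W^2;\,W\le L]}{L^2\Phi(L)}.$$
All bounds on $u'$ below are for large $t$ outside that set.

Let $g\ge1$. Every irreducible bridge satisfies at least one of $J<\delta N$, $W>N/g$ and $J\ge\delta gW$. Apply (2), the definition of $R$, and (3) to these three cases respectively. This gives
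$$\mathbb E[W^2;\,W\le L]\le C+R(g)+\frac{9L^2\Phi(L)}{e^{b\delta g}-1}.$$
The one-step bridge has $W=J=1$, so (3) also gives $L\Phi(L)\ge(e^b-1)/(9\mu)$. Consequently, simultaneously for all $g\ge1$,
$$u'(t)\le\frac{18}{e^{b\delta g}-1}+C\big(1+R(g)\big)e^{-t}. \tag{5}$$

We use (5) twice. First fix $g$ and let $t\to\infty$, using (1), and then let $g\to\infty$. This shows that $u'(t)\to0$, so
$$u(t)=o(t). \tag{6}$$

Next choose $g=t/(300u(t))$. By (6), $1\le g\le t$ for large $t$. With $z=e^{-1/L}/\mu$, unique factorization and (K) give
$$\frac1{B(z)}=\mathbb E\big[1-e^{-N/L}\big]\ge\tfrac12\,\mathbb E[\min(1,N/L)]\ge\tfrac12\Phi(L).$$
Hence $2B(z)/z\le4e\mu\,e^{u(t)}\le e^{2u(t)}$ for large $t$. The number $Q$ of Lemma 4 therefore satisfies
$$Q\le2eg\,e^{24gu(t)}\le2et\,e^{0.08t}\le e^{t/10}$$
for large $t$. So Lemma 4 applies, and $R(g)\le Ce^{0.4t}$.

Insert this in (5) and use $e^s-1\ge s^2/2$. For large $t$,
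$$u'(t)\le C\frac{u(t)^2}{t^2}+Ce^{-0.6t}\le C'\frac{u(t)^2}{t^2}.$$
Since $u\to\infty$,
$$\frac1{u(t)}=\int_t^\infty\frac{u'(s)}{u(s)^2}\,ds\le\frac{C'}t .$$
This contradicts (6). ∎

## 3. Branched polymers

### 3.1 Skeletons and counting

Two cells are *adjacent* if they are neighbouring vertices or, in case (B), edges with a common endpoint. A cell is adjacent to at most $4d$ cells.

We attach to each polymer $A$ a tree on its cells, called its *skeleton*. In case (T) the skeleton is $A$ itself. In the other cases, fix a translation-invariant total order on the pairs of adjacent cells, for instance a lexicographic one. The skeleton is then the minimal spanning tree of the adjacency graph of $A$. This is the unique spanning tree in which every non-tree edge is larger than all tree edges on the path between its ends.

That characterization passes to subtrees. So we have the following in all three cases.

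**Cutting property.** Deleting a skeleton edge $uv$ leaves the skeletons of two polymers $A_1\ni u$ and $A_2\ni v$. Given $(A_1,u)$ and $(A_2,v)$, each up to translation, there are at most $4d$ possibilities for $(A,u,v)$ up to translation.

Let $D(A)$ be the largest number of cells on a skeleton path. Then $\operatorname{diam}A\le D(A)$, and $D(A)\le D(A_1)+D(A_2)$ for every cut. Recall that every tree with $n$ vertices has a *centroid*, a vertex whose removal leaves components of size at most $n/2$.

Put $r_0=2$ in cases (T) and (S), and $r_0=1$ in case (B). Two polymers whose vertex sets are at $\ell^1$-distance exactly $r_0$ can be *linked* by adding one cell (together with two edges, in case (T)). Removing that cell leaves exactly the two original polymers as components.

The bounds in the next lemma go back to Madras [M1] (upper) and Janse van Rensburg [J] (lower). We include a proof that covers all three cases.

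**Lemma 5.** *With $\alpha=1-1/d$, for all $n\ge1$,*
$$e^{-C\log^2(2n)}\le t_n\lambda^{-n}\le Cn^{-\alpha}.$$

*Proof.* *Upper bound.* Let $A_1,A_2\in\mathcal P_n$. The polymer $A_1$ has at least $n/d$ vertices. By the Loomis–Whitney inequality, it meets at least $n^\alpha/d$ lattice lines in some coordinate direction. For each such line, slide $A_2$ in from infinity, keeping a fixed vertex of $A_2$ on the line, until its distance from $A_1$ first equals $r_0$. Then link the two polymers.

In the result, the link is the only cell whose removal leaves two components of size $n$. So the result determines the two pieces and their relative position, up to their order. Hence $t_{2n+1}\ge n^\alpha t_n^2/(2d)$. The numbers $x_n=n^\alpha t_n/(2d)$ therefore satisfy $x_{2n+1}\ge x_n^2$. Iterating gives $x_n\le\lambda^{n+1}$.

*Lower bound.* Let $b_n=t_n\lambda^{-n}$ and $\theta=1/(8d)$. For $n\ge2$, cut the skeleton between a centroid and its largest branch. Both parts have size at least $\theta n$. By the cutting property, $b_n\le4dn^3\max b_mb_{n-m}$, where the maximum is over $\theta n\le m\le(1-\theta)n$. Thus $y_n=4d\theta^{-6}n^3b_n$ satisfies $y_n\le\max y_my_{n-m}$.

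Suppose that, for some $n$, we had $y_m<1$ for all $m\in[\theta n,n]$. By induction there would be $\eta>0$ with $y_m\le e^{-\eta m}$ for all $m\ge\theta n$. This contradicts $b_m^{1/m}\to1$. So every interval $[\theta n,n]$ contains an $m$ with $b_m\ge cn^{-3}$. Use $b_n\ge b_mb_{n-m}$, with $b_0=1$, and repeat with $n-m$. This ends after $O(\log 2n)$ steps and gives the bound. ∎

### 3.2 A long path has many cheap cuts

This subsection concerns abstract finite trees. Let $u=w_1,\dots,w_k=v$ be the path between two vertices of a tree $T$. Root $T$ at $v$, and let $s_i$ be the number of descendants of $w_i$, including $w_i$. Define
$$p_T(u,v)=\frac1{s_1^2}\prod_{i=1}^{k-1}\frac{s_i^2}{s_i^2+(s_{i+1}-s_i)^2},\qquad q_T(u)=\max_vp_T(u,v).$$
By the next lemma, $-\log q_T(u)$ may be regarded as the cost of specifying $u$ in $T$.

**Lemma 6.** *For every finite tree, $\sum_uq_T(u)\le8$.*

*Proof.* Fix the root $v$. Consider a vertex with $s$ descendants, whose children have $n_1,n_2,\dots$ descendants, so that $s=1+\sum n_j$. Give weight $1/s^2$ to stopping at this vertex, and weight $n_j^2/(n_j^2+(s-n_j)^2)$ to moving to child $j$. Every denominator is at least $1+\sum n_j^2$, so these weights sum to at most $1$. The weight of descending from $v$ and stopping at $u$ is $p_T(u,v)$. Hence $\sum_up_T(u,v)\le1$.

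Let $n=|T|$ and let $o$ be a centroid. It suffices to show that $p_T(u,v)\le8p_T(u,o)$ for all $u,v$.

Let $w_j$ be the last common vertex of the paths from $u$ to $v$ and from $u$ to $o$. The numbers $s_1,\dots,s_{j-1}$ are the same for the two roots. For the root $v$ we have $s_j\ge n/2$, because the non-descendants of $w_j$ form a connected or empty set that avoids $o$. For either root, the $i$-th factor of the product lies between $s_i^2/s_{i+1}^2$ and $\min(1,2s_i^2/s_{i+1}^2)$.

If $j=1$, it follows that $p_T(u,v)\le4/n^2$ and $p_T(u,o)\ge1/n^2$. If $j\ge2$, the product of the factors with $i\ge j-1$ is at most $8s_{j-1}^2/n^2$ for the root $v$, and at least $s_{j-1}^2/n^2$ for the root $o$. All other factors agree. ∎

The next estimate adapts the classical maximal-function bound for the Marcinkiewicz integral.

**Lemma 7.** *If $m_1,\dots,m_k$ are positive integers with sum $n$, then*
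$$\sum_{1\le i<j\le k}\log\Big(1+\frac{m_j^2}{(m_i+\dots+m_{j-1})^2}\Big)\le8k\log\frac{en}k .$$

*Proof.* Put $a_i=m_1+\dots+m_{i-1}$. For $i<j$ and $\rho=m_j/(a_j-a_i)$,
$$\log(1+\rho^2)=\int_0^\rho\frac{2s\,ds}{1+s^2}\le4\int_0^\rho\frac{s\,ds}{(1+s)^2}=4\int_{a_j}^{a_{j+1}}\frac{y-a_j}{(y-a_i)^2}\,dy .$$

For $y\in(a_j,a_{j+1}]$ define
$$M(y)=\max_{i<j}\frac{j-i}{y-a_i},$$
with $M(y)=0$ if $j=1$. Then $M\le1$. For $j\ge2$ and $\Delta=y-a_j$, we have $y-a_i\ge\max\{\Delta,(j-i)/M(y)\}$. Hence
$$\sum_{i<j}\frac{\Delta}{(y-a_i)^2}\le\int_0^\infty\frac{\Delta\,dx}{\max\{\Delta,x/M(y)\}^2}=2M(y).$$
So the sum in the lemma is at most $8\int_0^nM(y)\,dy$.

We claim that $\{M>s\}$ has Lebesgue measure at most $k/s$. Each $y$ in this set is the right end of an interval $[a_i,y)$ whose length is less than $1/s$ times the number of points $a_1,\dots,a_k$ that it contains. Given a compact subset of $\{M>s\}$, select such an interval for its largest point. Then select one for its largest point not exceeding the left end of that interval, and so on. The selected intervals are disjoint and finite in number, and their closures cover the compact set. Their total length is at most $k/s$, which proves the claim.

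Therefore $\int_0^nM\le\int_0^1\min(n,k/s)\,ds=k\log(en/k)$. ∎

**Lemma 8.** *Let $T$ have $n\ge2$ vertices and degrees at most $4d$, and let $w_1,\dots,w_k$ be a longest path. Let $T_i^-\ni w_i$ and $T_i^+\ni w_{i+1}$ be the trees obtained by deleting the edge $w_iw_{i+1}$. Then*
$$\sum_{i=1}^{k-1}q_{T_i^-}(w_i)\,q_{T_i^+}(w_{i+1})\ge c\,k\,(k/n)^{20}.$$

*Proof.* Let $m_j$ be the size of the component of $w_j$ after all edges of the path are deleted. By definition,
$$-\log p_{T_i^+}(w_{i+1},w_k)=2\log m_{i+1}+\sum_{j>i+1}\log\Big(1+\frac{m_j^2}{(m_{i+1}+\dots+m_{j-1})^2}\Big).$$
Sum over $i$, using Lemma 7 and $\sum_j\log m_j\le k\log(n/k)$. The total is at most $10k\log(en/k)$. The same holds for $T_i^-$, by reversing the path.

By the arithmetic–geometric mean inequality, the sum in the statement is at least
$$(k-1)\,(en/k)^{-20k/(k-1)}.$$
Finally $n\le(4d)^k$ and $k\ge2$, so $(en/k)^{20/(k-1)}\le C$. ∎

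### 3.3 Proof of Theorem 2(a)

Fix $n$ and $\varepsilon$. Define
$$Y(A)=\Big(D(A)-\frac\varepsilon2|A|\Big)_+,\qquad G(h)=\sum_{m=1}^n\ \sum_{A\in\mathcal P_m}\lambda^{-m}e^{hY(A)}\qquad(0\le h\le1).$$
Every cut satisfies $Y(A)\le Y(A_1)+Y(A_2)$. By Lemma 5, $1/\lambda\le G(0)\le Cn^{1/d}$.

Write $q_A$ for the function $q$ of the skeleton of $A$. Suppose $|A|\ge2$ and $Y(A)>0$. Then $D(A)>\varepsilon|A|/2$ and $Y(A)\le D(A)$, so Lemma 8 gives
$$Y(A)\lambda^{-|A|}e^{hY(A)}\le C\varepsilon^{-20}\sum_{\text{cuts }uv}\Big(q_{A_1}(u)\lambda^{-|A_1|}e^{hY(A_1)}\Big)\Big(q_{A_2}(v)\lambda^{-|A_2|}e^{hY(A_2)}\Big).$$
Sum over $A$ with $|A|\le n$. By the cutting property and Lemma 6, the right sides add up to at most $C\varepsilon^{-20}\cdot4d\cdot(8G(h))^2$. Polymers of size one contribute at most a constant to $G'(h)$, and $G(h)\ge1/\lambda$. Hence there is a constant $C_1\ge\lambda$ such that
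$$G'(h)\le C_1\varepsilon^{-20}G(h)^2\qquad(0\le h\le1).$$

Integrating gives $1/G(h)\ge1/G(0)-C_1\varepsilon^{-20}h$. At $h_0=\varepsilon^{20}/(2C_1G(0))\le1$ we obtain $G(h_0)\le2G(0)$.

If $A\in\mathcal P_n$ has $D(A)\ge\varepsilon n$, then $Y(A)\ge\varepsilon n/2$. Therefore
$$\lambda^{-n}\,\#\{A\in\mathcal P_n:D(A)\ge\varepsilon n\}\le2G(0)e^{-h_0\varepsilon n/2}\le Cn^{1/d}\exp\big(-c\,\varepsilon^{21}n^{1-1/d}\big).$$
Divide by the lower bound of Lemma 5, and recall that $\operatorname{diam}A\le D(A)$. ∎

### 3.4 Proof of Theorem 2(b)

This last step is a quantitative form of Madras's reduction [M2].

Choose $a$ with $1/p<a<(d-1)/(21d)$. By part (a), for large $n$ at least half of the polymers in $\mathcal P_n$ have diameter at most $n^{1-a}$. Such a polymer has at least $n/d$ vertices and visits at most $2n^{1-a}$ heights. We can therefore translate it so that at least $n^a/(2d)$ of its vertices have height $0$.

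In each of these polymers choose an *entry* vertex with minimal first coordinate and an *exit* vertex with maximal first coordinate. Their heights lie in $[-n,n]$. So there is a family $\mathcal C$ of at least $t_n/(2(2n+1)^2)$ of these polymers with a common entry height and a common exit height. Reflecting the first coordinate gives a family $\mathcal C'$ in which the two heights are exchanged.

Given a large $m$, take $k=\lfloor m/(n+1)\rfloor$ blocks alternately from $\mathcal C$ and $\mathcal C'$. Translate each horizontally so that its entry vertex is the previous exit vertex plus $r_0e_1$, and link consecutive blocks there. Append a straight segment in direction $e_1$ at the last exit to reach size $m$. Finally, translate the chain horizontally so that it contains $0$.

The blocks can be recovered by sorting the cells by first coordinate (of the midpoint, in case (B)). So we obtain $|\mathcal C|^k$ distinct polymers, each with $\sigma\ge kn^a/(2d)$. Letting $m\to\infty$ and using Lemma 5,
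$$F(\beta)\ge\frac{\beta n^a/(2d)-C\log^2n}{n+1}.$$

Take $n=\lceil\beta^{-p}\rceil$. Since $ap>1$, the numerator tends to infinity as $\beta\downarrow0$. So $F(\beta)\ge\beta^p$ for small $\beta>0$. As $F$ is nondecreasing, it is positive for every $\beta>0$. ∎
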